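\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\IMG}{IMG}
\DeclareMathOperator{\diam}{diam}
\def\bC{{\mathbb{C}}}
\def\bP{{\mathbb{P}}}
\def\bZ{{\mathbb{Z}}}
\def\cI{{\mathcal{I}}}
\def\cN{{\mathcal{N}}}

\title[Contraction of iterated monodromy groups]{Postcritically finite endomorphisms: contraction of iterated monodromy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a postcritically finite endomorphism of $\bP^N$ of degree at least two. We prove that its iterated monodromy group is contracting, and that the limit dynamical system of this group is conjugate to the restriction of $f$ to the support of the measure of maximal entropy. This support is therefore connected and locally connected. These results extend a theorem of Nekrashevych from rational functions to all dimensions, with no condition on the postcritical divisor. The main step combines a minimum principle for the Green function with the algebraic cores of Sun--Zhao to show that all inverse branches shrink away from an algebraic attracting set.
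\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $N\geq1$ and a holomorphic map $f:\bP^N\to\bP^N$ of algebraic degree $d\geq2$. It is \emph{postcritically finite} (PCF) when the set
\[
P:=\bigcup_{n\geq1}f^n(\Crit(f))
\]
is algebraic. All iterates of $f$ are then coverings over $U:=\bP^N\setminus P$, so $\pi_1(U,t)$ acts on the tree of iterated preimages of a point $t\in U$. The group of tree automorphisms obtained in this way is the \emph{iterated monodromy group} $\IMG(f)$. It is \emph{contracting} if every element acts on all sufficiently deep subtrees through one fixed finite set of automorphisms. A contracting group has a \emph{limit dynamical system}, which is a quotient of a one-sided shift defined by a finite automaton. Precise definitions are in \S\ref{subsec:definitions}.

For $N=1$, Nekrashevych proved that $\IMG(f)$ is contracting and that its limit dynamical system is $f$ acting on its Julia set \cite[Th.~6.4.4]{Nek05}. This is the basis of the algebraic approach to PCF rational functions. The proof uses the expansion of the metric on the Thurston orbifold. We ask whether the theorem remains true for $N\geq2$.

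Nekrashevych's general theory applies once a map is known to be an expanding covering of orbispaces \cite[\S5.5]{Nek05}, \cite{Nek14}. In higher dimension the groups have been studied for particular maps, such as examples of Forn\ae ss--Sibony \cite{FS92} and of Koch \cite{Koch}; see \cite{BK,Nek12,Nek14}. To our knowledge, contraction of the group of an arbitrary PCF endomorphism was open even for $N=2$. Three things change when $N\geq2$. Critical cycles may fill subvarieties of positive dimension, the natural orbifold charts may be singular, and no uniformization theorem supplies an expanded metric.

Our first result answers the question.

\begin{mainthm}\label{main:contracting}
The iterated monodromy group of every PCF endomorphism of $\bP^N$ of degree at least two is contracting.
\end{mainthm}

Let $\mu$ be the measure of maximal entropy of $f$ and let $J$ be its support, the \emph{small Julia set}. Let $Z$ be the Zariski closure of the union of the periodic orbits that contain a critical point. We call $Z$ the \emph{superattracting locus}. It may be empty.

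\begin{mainthm}\label{main:limit}
Let $f$ be as in Theorem~\ref{main:contracting}. The limit dynamical system of $\IMG(f)$ is topologically conjugate to $f:J\to J$. Moreover:
\begin{enumerate}
\item $J$ is connected and locally connected;
\item $f|_J$ is a factor of the full shift on $d^N$ symbols, by a continuous map with fibers of bounded cardinality that sends the uniform Bernoulli measure to $\mu$;
\item $J$ is the set of points whose orbit does not converge to $Z$.
\end{enumerate}
\end{mainthm}

Both theorems are deduced from the following analytic statement. Diameters are taken in the Fubini--Study metric.

\begin{mainthm}\label{main:shrinking}
Let $f$ be as in Theorem~\ref{main:contracting}. Every point outside $Z$ has a connected open neighborhood $V$ such that the components of $f^{-n}(V)$ have degree over $V$ bounded independently of $n$, and their largest diameter tends to $0$ as $n\to\infty$.
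\end{mainthm}

For any endomorphism, Briend--Duval \cite{BD} showed that \emph{most} inverse branches near a general point shrink. Contraction of the group requires this of \emph{all} branches, including those that accumulate on $P$. Ueda \cite{Ueda} proved that the branches form a normal family, so the issue is to exclude nonconstant limits. Earlier results in this direction concern dimension two \cite{Jonsson,Rong,Ji}, maps satisfying transversality and hyperbolicity conditions \cite{Astorg}, and, in all dimensions, Fatou components and multipliers of cycles \cite{SZ,Le}. From the recent works we use one result, the algebraic core theorem of Sun--Zhao (Theorem~\ref{thm:core}).

\subsection{Strategy and plan}
We first show that $Z$ is exactly the set of points over which the local degrees of the iterates are unbounded, and that its components are algebraic cores. Hence $Z$ is an attracting set. Near a point outside $Z$, one finite branched cover makes every inverse branch of every iterate single-valued.

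Suppose that some limit of branches is nonconstant. Comparing distant terms of one backward orbit gives a second limit that fixes an analytic set of positive dimension. We collect all such sets into a \emph{neutral locus}. This locus stays in a compact subset of $\bP^N\setminus Z$, and it continues analytically from each chart to the next. On the other hand, the potential of the Green current is strictly superharmonic along it. The minimum principle then forces the neutral locus to be empty, which gives Theorem~\ref{main:shrinking}. The passage to the group follows Nekrashevych, with a count of short subpaths in place of orbifold length.

Section~\ref{sec:toy} contains the definitions and the case of monomial maps. Section~\ref{sec:Z} treats the superattracting locus, and Section~\ref{sec:branches} proves Theorem~\ref{main:shrinking}. Theorems~\ref{main:contracting} and~\ref{main:limit} are proved in Section~\ref{sec:proofs}. The last section gives examples in every dimension.

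\section{Toy example: monomial maps}\label{sec:toy}

\subsection{Preliminaries}\label{subsec:definitions}
We follow \cite[\S\S2.11, 3.6, 5.2]{Nek05}. Paths are concatenated from left to right. Since $f(P)\subset P$, we have $f^{-1}(U)\subset U$, so lifts of paths in $U$ stay in $U$.

Fix $t\in U$ and an alphabet $A$ with $d^N$ letters. Write $f^{-1}(t)=\{t_a\mid a\in A\}$, and choose paths $\ell_a$ in $U$ from $t$ to $t_a$. Extend this notation to words by the rule
\begin{equation}\label{eq:paths}
\ell_{vw}=\ell_w\cdot\bigl(\text{the lift of $\ell_v$ under $f^{|w|}$ that starts at $t_w$}\bigr),
\end{equation}
where $t_w$ is the endpoint of $\ell_w$. Then $v\mapsto t_v$ is a bijection $A^n\to f^{-n}(t)$, and $f(t_{va})=t_v$.

Let $\gamma$ be a loop in $U$ based at $t$. Its lift $\gamma_v$ under $f^{|v|}$ starting at $t_v$ ends at a point $t_{\gamma(v)}$. This defines the action of $\IMG(f)$ on words. By \eqref{eq:paths},
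\begin{equation}\label{eq:section}
\gamma(vw)=\gamma(v)\,(\gamma|_v)(w),\qquad\text{where}\quad
\gamma|_v:=\ell_v\cdot\gamma_v\cdot\ell_{\gamma(v)}^{-1}.
\end{equation}

\begin{defi}
The group $\IMG(f)$ is \emph{contracting} if it has a finite subset $\cN$ such that, for each $g\in\IMG(f)$, one has $g|_v\in\cN$ for all sufficiently long words $v$.

Two left-infinite sequences $\cdots a_2a_1$ and $\cdots b_2b_1$ are \emph{equivalent} if there are elements $g_n$, taken from a finite subset of $\IMG(f)$, with $g_n(a_n\cdots a_1)=b_n\cdots b_1$ for all $n$. The \emph{limit space} is the quotient of the compact space $A^{-\omega}$ of such sequences by this relation. Together with the map induced by deleting $a_1$, it forms the \emph{limit dynamical system}.
\end{defi}

\subsection{Contraction for monomial maps}
For $f[x_0:\cdots:x_N]=[x_0^d:\cdots:x_N^d]$ we have $U=(\bC^*)^N$ and $\IMG(f)=\bZ^N$. Take $t=(1,\ldots,1)$, $A=\{0,\ldots,d-1\}^N$ and $\ell_a(s)=e^{2\pi ias/d}$. Then $g|_a=\lfloor(g+a)/d\rfloor$ in each coordinate, so $\cN=\{-1,0,1\}^N$ works. Here $Z=P$ and $J$ is the unit torus.

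A tower of coverings does not by itself give contraction. The map $(x,y)\mapsto(x^3y,xy)$ is a double covering of $(\bC^*)^2$. Its exponent matrix $M$ has eigenvalues $2\pm\sqrt2$. We have $\bigcap_nM^n\bZ^2=0$, so the group is $\bZ^2$, and $g|_a=M^{-1}g+O(1)$. Since $M^{-1}$ has an eigenvalue greater than one, the group is not contracting. This map has points of indeterminacy on $\bP^2$. In \S\ref{subsec:neutral} the absence of such points enters through the continuity of the Green function.

\section{Local degrees and the superattracting locus}\label{sec:Z}

From now on $f$ is PCF and $X:=\bP^N$. For $y\in X$ put
\[
\nu(y):=\sup\{\deg_xf^n\mid n\geq0,\ f^n(x)=y\},\qquad Z':=\{y\mid\nu(y)=\infty\}.
\]
We have $\nu=1$ on $U$. We will see in Proposition~\ref{prop:cores} that $Z'=Z$.

\subsection{Product neighborhoods}
Fix an algebraic Whitney stratification of $X$ with connected strata, one of which is $U$. By the Thom--Mather theorem \cite[Part~I, \S1.4]{GM}, a point $y$ of a stratum $S$ has arbitrarily small open neighborhoods $B$ with a stratum-preserving homeomorphism
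\[
B\simeq D\times c(L).
\]
Here $D=B\cap S$ is a ball and $c(L)$ is the open cone over the link of $S$. We call $B$ a \emph{product neighborhood} of $y$, and always take it relatively compact in an affine chart. The set $B\setminus P$ is connected and has finitely generated fundamental group.

The next lemma is a version of \cite[Lem.~3.8]{Ueda}. Related statements along strata appear in \cite[\S2]{SZ} and \cite{DLTW}.

\begin{lem}\label{lem:one-point}
Let $C$ be a connected normal space and $C\to B$ a finite surjective map, unramified over $B\setminus P$. Then each point of $D$ has exactly one preimage in $C$.
\end{lem}

\begin{proof}
Each $y'\in D$ has arbitrarily small neighborhoods $B'$ for which $B'\setminus P\hookrightarrow B\setminus P$ is a homotopy equivalence. The part of $C$ over $B\setminus P$ is a connected covering, because $C$ is normal. So its part over $B'\setminus P$ is connected too. By density, the preimage of $B'$ is connected. Now let $B'$ shrink to $y'$.
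\end{proof}

\begin{lem}\label{lem:nu}
The function $\nu$ is constant on strata, and $\nu\leq\nu(y)$ on a product neighborhood of $y$. The set $Z'$ is algebraic, $f(Z')=Z'$, and $f$ permutes the irreducible components of $Z'$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:one-point} to the components of $f^{-n}(B)$. For $y'\in D$, it shows that $\nu(y')$ is the supremum of the degrees over $B$ of all these components, for all $n$. This proves the first two claims. Thus $Z'$ is a closed union of strata, hence algebraic.

Multiplicativity of local degrees gives
\[
\max_{f(x)=y}\nu(x)\ \leq\ \nu(y)\ \leq\ d^N\max_{f(x)=y}\nu(x),
\]
so $f(Z')=Z'$. Each component of $Z'$ is therefore the image of a component. As there are finitely many, $f$ permutes them.
\end{proof}

\subsection{Algebraic cores and trapping neighborhoods}
For a point $p$ of period $a$, let $r(p)$ be the number of nonzero eigenvalues of $d_pf^a$, counted with multiplicity.

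\begin{thm}[{Sun--Zhao \cite[Th.~2]{SZ}}]\label{thm:core}
For every periodic point $p$ of a PCF endomorphism $f$, there are an irreducible subvariety $W_p\ni p$ of dimension $r(p)$ and an iterate $F$ of $f$ such that $F(W_p)=W_p$ and $F^*\cI_{W_p}\subset\cI_{W_p}^2$. Here $\cI_{W_p}$ is the ideal sheaf of $W_p$.
\end{thm}

\begin{prop}\label{prop:cores}
We have $Z'=Z$, and every irreducible component of $Z$ is one of the varieties $W_p$.
\end{prop}

\begin{proof}
Let $W$ be a component of $Z'$. We first show that some member of its cycle lies in $\Crit(f)$.

Suppose not. Let $E$ be the union of the critical points in this cycle and of the components of $Z'$ outside the cycle. No set $f^k(E)$ contains $W$, so there is $y\in W\setminus\bigcup_{k\geq0}f^k(E)$. A backward orbit of $y$ meets no critical point while it stays in $Z'$. If it leaves $Z'$, that step has local degree at most $d^N$. The remaining steps together contribute at most $\max_{X\setminus Z'}\nu$, which is finite by Lemma~\ref{lem:nu}. Hence $\nu(y)<\infty$, a contradiction.

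It follows that every periodic orbit through $W$ contains a critical point. Periodic points are Zariski dense in $W$ by Fakhruddin's theorem on polarized endomorphisms \cite[Th.~5.1]{Fak}. Thus $Z'\subset Z$. Conversely $\nu=\infty$ on every cycle that contains a critical point, so $Z\subset Z'$.

Choose a periodic point $p$ in the dense stratum of $W$ and in no other component of $Z$. Then $r(p)<N$. Let $F$ be an iterate fixing $p$ and $W$. Take a product neighborhood $B$ of $p$ with $B\cap W=D$, and apply Lemma~\ref{lem:one-point} to the component of $F^{-1}(B)$ containing $p$. We find that $F|_W$ is injective near $p$, hence locally biholomorphic there. Therefore $r(p)\geq\dim W$.

Now let $F$ be as in Theorem~\ref{thm:core}. Since $W_p\neq X$, the inclusion $F^*\cI_{W_p}\subset\cI_{W_p}^2$ shows that $F$ is critical at a general point of $W_p$, hence on all of $W_p$. As $F(W_p)=W_p$, we get $W_p\subset Z'$. The choice of $p$ gives $W_p\subset W$, and comparing dimensions gives $W_p=W$.
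\end{proof}

\begin{cor}\label{cor:trap}
The set $Z$ has arbitrarily small open neighborhoods $O$ such that $f(O)\subset O$ and $f^n|_O$ converges uniformly to $Z$. In particular, every compact subset of $X\setminus Z$ lies in a compact set $K\subset X\setminus Z$ with $f^{-1}(K)\subset K$.
\end{cor}

\begin{proof}
If $Z=\varnothing$, take $O=\varnothing$. Otherwise choose $m$ such that $(f^m)^*\cI_W\subset\cI_W^2$ for all components $W$ of $Z$. Let $\delta_W$ be the largest Fubini--Study norm of a finite set of sections generating a twist of $\cI_W$. By compactness, $\delta_W\circ f^m\leq C\delta_W^2$ for a constant $C$.

For $\varepsilon<1/(2C)$, the set $O_\varepsilon:=\bigcup_W\{\delta_W<\varepsilon\}$ is mapped into $O_{\varepsilon/2}$ by $f^m$. Take $O:=\bigcap_{0\leq j<m}f^{-j}(O_\varepsilon)$ with $\varepsilon$ small, and $K:=X\setminus O$.
\end{proof}

\section{Inverse branches and the Green function}\label{sec:branches}

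\subsection{Uniformizing charts}
Let $y\notin Z$ and let $B$ be a product neighborhood of $y$. By Lemma~\ref{lem:nu}, $B\cap Z=\varnothing$. The group $\pi_1(B\setminus P)$ acts on the tree of preimages of a base point, and its orbits have at most $\nu(y)$ elements. A finitely generated group has only finitely many subgroups of a given index. Hence \emph{this action factors through a finite group}.

The covering of $B\setminus P$ defined by the kernel extends to a finite map
\[
\pi:\widehat B\longrightarrow B
\]
from a connected normal space \cite{GR}. We call it a \emph{chart} at $y$. A \emph{branch of order $n$} is a holomorphic map $\sigma:\widehat B\to X$ with $f^n\circ\sigma=\pi$.

Suppose that $\pi(z)\notin P$ and $f^n(x)=\pi(z)$. Then exactly one branch of order $n$ sends $z$ to $x$. Indeed, it exists over $B\setminus P$ by the lifting criterion, and it extends by Riemann's theorem. Every component of $f^{-n}(B)$ is the image of a branch.

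Charts are compatible in the following sense. Let $B_2\subset B$ be a product neighborhood of any point of $B$. Each component of $\pi^{-1}(B_2)$ is the cover defined by the kernel of the action of $\pi_1(B_2\setminus P)$ on the tree. It is therefore isomorphic to $\widehat B_2$ over $B_2$. Under such an isomorphism, every branch on $\widehat B_2$ extends uniquely to $\widehat B$.

\subsection{Normality}
Let $\widetilde f:\bC^{N+1}\to\bC^{N+1}$ be a homogeneous lift of $f$, and let $G:=\lim d^{-n}\log\|\widetilde f^{\,n}\|$ be its Green function. We recall from \cite{DS} that $G\circ\widetilde f=dG$, and that
\[
u([v]):=G(v)-\log\|v\|
\]
is a well-defined continuous function on $X$.

A \emph{limit branch} on $\widehat B$ is a locally uniform limit of branches whose orders tend to infinity. The first part of the next lemma, with its proof, is due to Ueda \cite[Th.~2.1]{Ueda}.

\begin{lem}\label{lem:normal}
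The branches of all orders on a chart form a normal family. Every limit branch $\tau$ has local holomorphic lifts $\widetilde\tau$ to $\bC^{N+1}\setminus\{0\}$ with $G\circ\widetilde\tau=0$. There is one compact set $K_0\subset X\setminus Z$ that contains the images of all limit branches on all charts.
\end{lem}

\begin{proof}
Choose a holomorphic section $s:B\to\bC^{N+1}\setminus\{0\}$ with $G\circ s$ bounded. On a simply connected open subset of $\widehat B$, a branch $\sigma$ of order $n$ has a lift $\widetilde\sigma$ with $\widetilde f^{\,n}\circ\widetilde\sigma=s\circ\pi$, obtained by extracting a $d^n$-th root. Then
\[
G\circ\widetilde\sigma=d^{-n}\,G\circ s\circ\pi.
\]
So these lifts are uniformly bounded and bounded away from $0$. Montel's theorem gives the first two claims.

Fix $O$ as in Corollary~\ref{cor:trap}. For $z\in\widehat B$ we have $\pi(z)\notin Z$, so $\pi(z)\notin f^n(O)$ for large $n$. Hence $\sigma(z)\notin O$ for all branches of large order, and we can take $K_0:=X\setminus O$.
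\end{proof}

\begin{lem}\label{lem:stable}
Let $K\subset X\setminus Z$ be compact and $\varepsilon>0$. There is $\delta>0$ such that, for every $n\geq0$, a connected set $E$ satisfies $\diam E<\varepsilon$ whenever $f^n(E)$ meets $K$ and has diameter less than $\delta$.
\end{lem}

\begin{proof}
Take a chart at $y\in K$. By Lemma~\ref{lem:one-point}, $\pi^{-1}(y)$ is a single point, and the branches are equicontinuous at that point. So $y$ has a neighborhood $V$ such that $\diam\sigma(\pi^{-1}(V))<\varepsilon$ for every branch $\sigma$. Each component of $f^{-n}(V)$ lies in one of these sets. Cover $K$ by finitely many such $V$ and take a Lebesgue number.
\end{proof}

\subsection{The neutral locus}\label{subsec:neutral}
For a limit branch $\tau$ on a chart $\pi:\widehat B\to B$, consider the closed analytic set
\[
A_\tau:=\{z\in\widehat B\mid\tau(z)=\pi(z)\}.
\]

\begin{defi}
The \emph{neutral locus} $\Lambda$ is the set of all points $\pi(z)$, where $\pi$ is any chart and $z$ is a non-isolated point of $A_\tau$ for some limit branch $\tau$ on it.
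\end{defi}

By Lemma~\ref{lem:normal}, $\Lambda\subset K_0$.

\begin{lem}\label{lem:continue}
Let $y\in\Lambda$, and let $\pi_1:\widehat B_1\to B_1$ be any chart with $y\in B_1$. There is a limit branch $\tau_1$ on $\widehat B_1$ such that $A_{\tau_1}$ has a non-isolated point over $y$.
\end{lem}

\begin{proof}
Let $\pi:\widehat B\to B$, $\tau=\lim\sigma_j$ and $z$ be as in the definition, with $\pi(z)=y$. Take a product neighborhood $B_2\subset B\cap B_1$ of $y$. Identify $\widehat B_2$ with the component of $\pi^{-1}(B_2)$ containing $z$, and also with a component of $\pi_1^{-1}(B_2)$. Restrict each $\sigma_j$ to $\widehat B_2$ and extend it to $\widehat B_1$. A subsequence of the extensions converges to a limit branch $\tau_1$ that agrees with $\tau$ on $\widehat B_2$.
\end{proof}

\begin{prop}\label{prop:empty}
The neutral locus is empty.
\end{prop}

\begin{proof}
Suppose not. Choose $y_k\in\Lambda$ with $u(y_k)\to\inf_\Lambda u$ and $y_k\to y\in K_0$. Fix a chart $\pi:\widehat B\to B$ at $y$, and affine coordinates $w$ on $B$. Choose $c>0$ so small that $\frac12\log(1+|w|^2)-c|w|^2$ is plurisubharmonic on $B$. Choose $\rho>0$ such that, for large $k$, the ball $D_k:=\{|w-w(y_k)|<\rho\}$ is relatively compact in $B$.

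By Lemma~\ref{lem:continue}, there are a limit branch $\tau$ on $\widehat B$, depending on $k$, and an irreducible component $Y$ of $A_\tau$ of positive dimension with $y_k\in\pi(Y)$. Note that $\pi(Y)\subset\Lambda$.

We regard $u$ and $w$ as functions on $Y$ through $\pi$. Since $\tau=\pi$ on $Y$, a local lift from Lemma~\ref{lem:normal} has the form $\widetilde\tau=\lambda\cdot(1,w)$ on $Y$, with $\lambda$ holomorphic and nowhere zero. The equation $G\circ\widetilde\tau=0$ becomes
\[
-u=\log|\lambda|+\tfrac12\log(1+|w|^2)\qquad\text{on }Y.
\]
Hence $-u-c|w-w(y_k)|^2$ is plurisubharmonic on $Y$. The set $Y\cap\pi^{-1}(\overline{D_k})$ is compact, and $\widehat B$ contains no compact analytic set of positive dimension. The maximum principle therefore gives a point $y'\in\pi(Y)\cap\partial D_k$ with $u(y')+c\rho^2\leq u(y_k)$.

Thus $\inf_\Lambda u+c\rho^2\leq u(y_k)$ for all large $k$, which is absurd.
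\end{proof}

The next argument turns a nonconstant limit into one with many fixed points. The same device is used for forward iterates in the study of Fatou limit maps; compare \cite[\S2]{SZ}.

\begin{prop}\label{prop:constant}
Every limit branch is constant.
\end{prop}

\begin{proof}
Assume that some limit branch is nonconstant. It is then nonconstant on every open subset of its chart. So there are concentric balls $\Omega'\Subset\Omega\Subset U$, a number $\varepsilon>0$, and inverse branches $\sigma:\Omega\to U$ of arbitrarily high iterates of $f$, with $\diam\sigma(\Omega')\geq\varepsilon$.

Choose $K\supset\overline\Omega$ as in Corollary~\ref{cor:trap}, and $\delta$ as in Lemma~\ref{lem:stable}. For each of these branches $\sigma$ and each $k$ at most its order, we have $\diam f^k(\sigma(\Omega'))\geq\delta$. There are finitely many branches of each order. K\"onig's lemma thus gives branches $\sigma_n$ of order $n$ on $\Omega$ with
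\[
f\circ\sigma_{n+1}=\sigma_n,\qquad\diam\sigma_n(\Omega')\geq\delta\quad\text{for all }n.
\]
Choose $n_j$ such that $n_{j+1}-n_j\to\infty$ and $\sigma_{n_j}$ converges to a map $h:\Omega\to K$. This map is nonconstant.

Take a chart $\pi:\widehat B\to B$ at a point of $h(\Omega)$. There are a ball $\Omega''\subset\Omega$ and a compact set $L\subset B$ with $\sigma_{n_j}(\Omega'')\subset L$ for large $j$. These images avoid $P$, so the maps lift to $\widehat\sigma_j:\Omega''\to\pi^{-1}(L)$. Let $\tau_j$ be the branch of order $n_{j+1}-n_j$ on $\widehat B$ for which
\[
\tau_j\circ\widehat\sigma_j=\sigma_{n_{j+1}}
\]
holds at one point of $\Omega''$. By uniqueness of lifts, it holds on all of $\Omega''$.

Along a subsequence, $\tau_j$ converges to a limit branch $\tau$. For $x\in\Omega''$, let $z\in\pi^{-1}(L)$ be an accumulation point of $\widehat\sigma_j(x)$ along this subsequence. Then $\tau(z)=h(x)=\pi(z)$. Hence $\pi(A_\tau)$ contains the uncountable set $h(\Omega'')$, and $A_\tau$ has a non-isolated point. This contradicts Proposition~\ref{prop:empty}.
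\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:shrinking}]
Take a chart $\pi:\widehat B\to B$ at $y\notin Z$ and a connected open neighborhood $V\Subset B$ of $y$. The components of $f^{-n}(V)$ have degree at most $\nu(y)$. Each lies in $\sigma(\pi^{-1}(\overline V))$ for a branch $\sigma$ of order $n$. By Lemma~\ref{lem:normal} and Proposition~\ref{prop:constant}, the diameters of these sets tend to zero uniformly.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Short loops and contraction}
Choose finitely many loops generating $\pi_1(U,t)$. By Corollary~\ref{cor:trap}, there is a compact set $K\subset X\setminus Z$ with $f^{-1}(K)\subset K$ that contains these loops and the paths $\ell_a$. It then contains every $\ell_v$. Every element of $\IMG(f)$ is represented by a loop in $K\cap U$.

Cover $K$ by finitely many neighborhoods $V_i\Subset B_i$ as in the proof of Theorem~\ref{main:shrinking}. Fix $\eta>0$ such that every set of diameter less than $3\eta$ that meets $K$ lies in some $V_i$. Let $\varepsilon_n$ be the largest diameter of a component of one of the sets $f^{-n}(V_i)$. Then $\varepsilon_n\to0$.

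For a path $\gamma$ in $U$, let $m(\gamma)$ be the least number of pieces in a subdivision of $\gamma$ whose pieces all meet $K$ and have diameter less than $\eta$. This number is finite for paths in $K\cap U$. For any lift $\gamma'$ of $\gamma$ under $f^n$,
\begin{equation}\label{eq:diam}
\diam\gamma'\leq m(\gamma)\,\varepsilon_n.
\end{equation}

\begin{lem}\label{lem:finite}
For each integer $q$, the loops $\gamma$ at $t$ with $m(\gamma)\leq q$ represent only finitely many elements of $\IMG(f)$.
\end{lem}

\begin{proof}
Choose a finite set $E\subset U$ containing $t$ such that every point of $X$ is at distance less than $\eta$ from $E$. Subdivide $\gamma$ into at most $q$ pieces as above. Join each interior subdivision point $x$ to a point of $E$ by a path in $U$ that stays in the ball of radius $\eta$ around $x$. This is possible because a divisor does not disconnect a ball.

So $\gamma$ is homotopic in $U$ to a product of at most $q$ paths, each of which joins two points of $E$ inside some $B_i\setminus P$. A path in $U$ induces an isomorphism between the preimage trees of its endpoints. The group $\pi_1(B_i\setminus P)$ acts through a finite group, so only finitely many isomorphisms occur for given $i$ and given endpoints. The element represented by $\gamma$ is a composition of at most $q$ of them.
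\end{proof}

\begin{lem}\label{lem:bounded}
There is an integer $M$ such that $m(\ell_v)\leq M$ for all words $v$.
\end{lem}

\begin{proof}
Fix $n_0\geq1$ with $\varepsilon_{n_0}<\eta/2$. Grouping the pieces in pairs shows that every lift $\gamma'$ of a path $\gamma$ under $f^{n_0}$ has $m(\gamma')\leq\lceil m(\gamma)/2\rceil$. Put $M:=2\max_{|w|\leq n_0}m(\ell_w)$. For $|w|=n_0$, formula \eqref{eq:paths} gives
\[
m(\ell_{vw})\leq M/2+\lceil m(\ell_v)/2\rceil.
\]
The lemma follows by induction on the length of the word.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:contracting}]
Let $\cN$ be the set of elements represented by loops with $m\leq2M+1$. It is finite by Lemma~\ref{lem:finite}. Let $\gamma$ be a loop in $K\cap U$. By \eqref{eq:diam}, $m(\gamma_v)=1$ for all sufficiently long $v$. Then \eqref{eq:section} and Lemma~\ref{lem:bounded} give $m(\gamma|_v)\leq2M+1$, so $\gamma|_v$ represents an element of $\cN$.
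\end{proof}

\subsection{The limit dynamical system}
For $\xi=\cdots a_2a_1\in A^{-\omega}$, write $t_n(\xi):=t_{a_n\cdots a_1}$. If $k>n$, then $t_n(\xi)$ and $t_k(\xi)$ are joined by a lift of $\ell_{a_k\cdots a_{n+1}}$ under $f^n$. Their distance is at most $M\varepsilon_n$. Hence $t_n$ converges uniformly to a continuous map
\[
\Pi:A^{-\omega}\longrightarrow K.
\]
It satisfies $f(\Pi(\cdots a_2a_1))=\Pi(\cdots a_3a_2)$.

\begin{lem}\label{lem:fibers}
Two sequences $\xi=\cdots a_2a_1$ and $\zeta=\cdots b_2b_1$ are equivalent if and only if $\Pi(\xi)=\Pi(\zeta)$. In this case the elements $g_n$ can be chosen in $\cN$.
\end{lem}

\begin{proof}
Suppose that they are equivalent. Then $t_n(\xi)$ and $t_n(\zeta)$ are joined by a lift under $f^n$ of one of finitely many loops in $K\cap U$. By \eqref{eq:diam}, $\Pi(\xi)=\Pi(\zeta)$.

Conversely, suppose that $\Pi(\xi)=\Pi(\zeta)$ and fix $n$. For large $k$, the points $t_k(\xi)$ and $t_k(\zeta)$ lie in $f^{-n}(U)$ and in an arbitrarily small ball around their common limit. So they can be joined by a path $\alpha$ in $f^{-n}(U)$ with $\diam f^n(\alpha)<\eta$. The loop
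\[
\gamma:=\ell_{a_k\cdots a_{n+1}}\cdot f^n(\alpha)\cdot\ell_{b_k\cdots b_{n+1}}^{-1}
\]
has $m(\gamma)\leq2M+1$. Its lift under $f^n$ starting at $t_n(\xi)$ goes to $t_k(\xi)$, follows $\alpha$, and ends at $t_n(\zeta)$. Thus $\gamma$ represents an element of $\cN$ that sends $a_n\cdots a_1$ to $b_n\cdots b_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:limit}]
Since $t\notin P$, the uniform probability measures on $f^{-n}(t)$ converge to $\mu$ \cite{BD,DS}. They are the images under $t_n$ of the uniform Bernoulli measure. So $\Pi$ sends this measure to $\mu$. The Bernoulli measure has full support, hence $\Pi(A^{-\omega})=J$. By Lemma~\ref{lem:fibers}, $\Pi$ induces a continuous bijection from the compact limit space onto $J$. This is the required conjugacy.

For (1), we use that the limit space of a finitely generated, contracting, level-transitive and self-replicating group is connected and locally connected \cite[Th.~3.6.3]{Nek05}. Here \emph{self-replicating} means that $g\mapsto g|_a$ maps the stabilizer of a letter $a$ onto the whole group. Our action is transitive on each level because $f^{-n}(U)$ is connected. It is self-replicating by \eqref{eq:section}, because $\pi_1(f^{-1}(U),t_a)\to\pi_1(U,t_a)$ is surjective.

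For (2), it remains to bound the fibers of $\Pi$. By Lemma~\ref{lem:fibers}, the sequences in one fiber have at most $\#\cN$ distinct endings of each length. So each fiber has at most $\#\cN$ elements.

For (3), the set $J$ is invariant and contained in $K$, so no orbit in $J$ converges to $Z$. Conversely, suppose that $f^{n_j}(x)\to y\notin Z$ with $n_j\to\infty$. Take $V$ at $y$ as in Theorem~\ref{main:shrinking}, a point $e\in V\cap U$, and a path $\beta$ in $U$ from $t$ to $e$. For large $j$, the component of $f^{-n_j}(V)$ containing $x$ contains a preimage of $e$. A lift of $\beta$ joins this preimage to a point of $f^{-n_j}(t)$. By Theorem~\ref{main:shrinking}, applied at $y$ and along $\beta$, the diameters of the component and of the lift tend to zero. Every point of $f^{-n}(t)$ is within $M\varepsilon_n$ of $J$. Hence $x\in J$.
\end{proof}

\section{Examples in every dimension}

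\subsection{Koch's unicritical maps}
We end with maps, taken from Koch's construction \cite{Koch}, for which $Z$ is neither empty nor equal to $P$. For these maps both the trapping neighborhoods and the branched charts are needed.

Fix $k\geq2$, a positive multiple $l$ of $k$, and a $d$-th root of unity $\omega\neq1$. Put $n:=l+k$. The nonconstant configurations $(x_1,\ldots,x_n)\in\bC^n$, modulo affine maps of $\bC$, form a space $\bP^{n-2}$. Define $x_0$ by $x_n-x_0=\omega(x_l-x_0)$, and set
\[
f(x):=\bigl(0,(x_1-x_0)^d,\ldots,(x_{n-1}-x_0)^d\bigr).
\]
The differences $x_i-x_0$ with $1\leq i<n$ are homogeneous coordinates. So $f$ is an endomorphism whose critical locus is the union of the hyperplanes $\{x_i=x_0\}$.

Write $H_{i,j}:=\{x_i=x_j\}$ for distinct $i,j\in\{1,\ldots,n\}$. Put $s(i):=i+1$ for $i<n$, and $s(n):=l+1$. Then
\[
f(\{x_i=x_0\})=H_{1,i+1},\qquad f(H_{i,j})=H_{s(i),s(j)}\quad\text{if }\{i,j\}\neq\{l,n\}.
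\]
The remaining hyperplane $H_{l,n}=\{x_l=x_0\}$ is the only critical one among the $H_{i,j}$. Hence $f$ is PCF, and $P$ is contained in the braid arrangement.

Since $k$ divides $l$, we have $f^l(H_{l,n})=H_{l,n}$, so $H_{l,n}\subset Z$. The hyperplane $H_{l+1,l+2}$ lies in the forward orbit of $H_{1,2}$, so it is postcritical. It is periodic, and its cycle contains no critical hyperplane. By the first step in the proof of Proposition~\ref{prop:cores}, it is not contained in $Z$. Thus $\varnothing\neq Z\neq P$.

For all these maps, Theorems~\ref{main:contracting} and~\ref{main:limit} show that $\IMG(f)$ is a contracting quotient of the pure braid group on $n$ strands. Its limit space is the small Julia set of $f$ in $\bP^{n-2}$.

\end{document}
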